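\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{it}{6pt}{6pt}{\itshape}{}{\bfseries}{.}{.5em}%
  {(\thmnumber{#2})\ \thmname{#1}\thmnote{ \textup{(#3)}}}
\newtheoremstyle{rm}{6pt}{6pt}{\rmfamily}{}{\bfseries}{.}{.5em}%
  {(\thmnumber{#2})\ \thmname{#1}\thmnote{ (#3)}}
\theoremstyle{it}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{rm}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{facts}[theorem]{Known results}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{theorem}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}
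\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\title[The dimension of the moduli of rank 2 bundles]
 {The dimension of the moduli space of rank 2 bundles on projective 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic $0$, the dimension of the moduli space of stable rank $2$
vector bundles on $\PP^3$ is determined for every large second Chern class
$n$. It is $(3n^2+14n+15)/4$ if $c_1=0$ and $n$ is odd, it is
$(3n^2+8n+32)/4$ if $c_1=0$ and $n$ is even, and it is $(3n^2+14n+8)/4$ if
$c_1=-1$ and $n$ is even. In each case, exactly one irreducible component has
this dimension. The dimension is also determined for stable reflexive
sheaves. The main step shows that a sheaf with quadratically many first-order
deformations is very unstable on some surface of bounded degree.
\end{abstract}

\maketitle
\tableofcontents

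\section{Introduction}

We first recall the history of the problem, then state the results, and then
describe the method.

Let $M(c_1,n)$ be the moduli space of stable rank $2$ vector bundles on
$\PP^3$ with first Chern class $c_1\in\{0,-1\}$ and second Chern class $n$.
If $c_1=-1$, then $n$ must be even. In 1978, Hartshorne \cite{Ha78} made a
systematic study of these spaces. By deformation theory, each component has
dimension at least $8n-3+2c_1$. The same year, Barth and Hulek \cite{BH} found
families of larger dimension. So the question arose of what the dimension of
$M(c_1,n)$ is.

Around 1980, Ellingsrud and Str\o mme \cite{ES} and Hartshorne
\cite[\S9]{Ha80} analyzed the bundles whose spectrum is as long as possible.
For $k\ge2$, these bundles form a component of $M(0,2k-1)$ of dimension
$3k^2+4k+1$, and a component of $M(-1,2k)$ of dimension $3k^2+7k+2$. In 1988,
Ein \cite{Ein} placed these components in a three-parameter series. Many more
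series have been found since; see \cite{AJTT} and \cite{FS} for recent ones
and for references. All this work bounds the dimension from below.

In 1997, Rao \cite[Cor.\,2.8]{Rao} bounded it from above in characteristic
$2$, by $n^2+4n+1$ if $c_1=0$ and by $n^2+4n-1$ if $c_1=-1$. He remarked that
his bound is probably too coarse. We know of no earlier upper bound, in any
characteristic, with the correct leading term.

Our main result, \eqref{thMain}, answers the question in characteristic $0$
for all large $n$:
\[
 \dim M(c_1,n)=\begin{cases}
  (3n^2+14n+15)/4 & \text{if $c_1=0$ and $n$ is odd,}\\
  (3n^2+8n+32)/4  & \text{if $c_1=0$ and $n$ is even,}\\
  (3n^2+14n+8)/4  & \text{if $c_1=-1$ and $n$ is even.}
 \end{cases}
\]
Moreover, just one component has this dimension. In the first and third cases,
it is the classical component above. In the second, its general member is
obtained from a null-correlation bundle by two elementary transforms along a
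plane. What is new is not the families, but the upper bound and the
uniqueness. We do not compute how large $n$ must be.

The proof passes through reflexive sheaves, and it answers the same question
for them. Namely, for large $n$ and with $c_3$ allowed to vary, their moduli
space has dimension $n^2+2n+5$ if $c_1=0$, and $n^2+3n+1$ if $c_1=-1$; see
\eqref{thRefl}.

Here is the method. Given a reflexive sheaf $F$, form the graded module
$M:=\bigoplus_j\Ext^1(F,F(j))$ over the polynomial ring. Up to a shift, its
graded dual is $\bigoplus_j\Ext^2(F,F(j))$. This duality bounds the first
difference of the Hilbert function of $M$ by about $2c_2$ in negative degrees.
The argument is modeled on Hartshorne's treatment of the spectrum
\cite[\S7]{Ha80}, with the endomorphisms of $F$ in place of $F$.

So if $F$ has quadratically many deformations, then $M$ has an element of very
negative degree, and a form of comparatively small degree annihilates it.
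Consequently, $F$ is very unstable on some component of the zero locus of that
form. Bogomolov's inequality then bounds the degree of this component by a
constant.

We next transform $F$ along this surface. For a plane, this operation is
Hartshorne's reduction step \cite[\S9]{Ha80}. It lowers $c_2$ by a definite
fraction, and we bound the number of parameters it forgets. The resulting
recursion shows that, in a largest family of bundles, the surface is a plane,
and the instability is almost as great as it can be. Two exact reduction
steps then identify the family.

Section 2 collects known results, and explains how parameters are counted.
Section 3 studies elementary transforms along an arbitrary integral surface.
Section 4 produces the unstable surface, and Section 5 solves the recursion.
Section 6 treats bundles, and Section 7 treats reflexive sheaves.

\section{Preliminaries}

\begin{setup}\label{se2}
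Fix an algebraically closed ground field $K_0$ of characteristic $0$, and an
algebraically closed extension $\Omega$ of infinite transcendence degree.
Moduli spaces are taken over $K_0$, and transcendence degrees are too unless
another field is named. Sheaves are taken over $\Omega$. Set
$\PP:=\PP^3_\Omega$, and let $S$ be its homogeneous coordinate ring. Stability
means slope stability.

Let $F$ be a reflexive sheaf of rank $2$ on $\PP$ or on a plane. It is locally
free off a finite set, which is empty in the case of a plane. On a general
line, say $F$ restricts to $\OO(a)\oplus\OO(a')$. Set
\[
 m(F):=c_2(F)-c_1(F)^2/4,\qquad \mu(F):=\max\{m(F),1\},\qquad s(F):=|a-a'|.
\]
Call $s(F)$ the \emph{spread} of $F$. All three numbers are unchanged by
twisting.

Set $b(t):=(t+1)(t+2)/2$. Then $h^0(\OO_{\PP^2}(j))\le b(j)$ for every integer
$j$, with equality if $j\ge-2$. Also,
\begin{equation}\label{eqb}
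 b(t+z)+b(t-z)=2b(t)+z^2 .
\end{equation}
\end{setup}

\begin{facts}\label{facts}
Let $F$ be as in \eqref{se2}. We use the following results.

(1) If $F$ is semistable, then $s(F)\le1$ by the Grauert--M\"ulich Theorem,
and $m(F)\ge0$ by Bogomolov's inequality; see \cite{HL} or
\cite[\S3]{Ha80}.

(2) A section of $F$ that vanishes on no divisor yields an exact sequence
\[
 0\to\OO\to F\to I_Y(c_1)\to0,
\]
where $Y$ has degree $c_2$, and is empty or Cohen--Macaulay of codimension
$2$. On $\PP$, the extension class is a section of $\omega_Y(4-c_1)$, whose
zeros are the points where $F$ is not locally free; see \cite[\S4]{Ha80}.

(3) Let $E$ be a stable bundle on $\PP$ with $c_1\in\{0,-1\}$ and $c_2=n$.
Then there are integers $k_1,\dots,k_n$, its \emph{spectrum}, with
$h^1(E(j))=\sum_i h^0(\OO_{\PP^1}(k_i+j+1))$ for $j\le-1$. Their values fill
an interval of integers, which is symmetric about $c_1/2$; see \cite{BE} and
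\cite[\S7]{Ha80}.

(4) Let $F$ be stable on $\PP$ with $c_1\in\{0,-1\}$. Then $c_2\ge1$. If
$(c_1,c_2)=(0,1)$, then $F$ is a null-correlation bundle $N$. These bundles
form an irreducible family of dimension $5$. Moreover, $N(1)$ is globally
generated, $H^1(N(j))=0$ for $j\ne-1$, and $H^2(N(j))=0$ for $j\ne-3$. If
$(c_1,c_2)=(-1,1)$, then $F$ is the cokernel $R_p$ of the map
$\OO(-2)\to\OO(-1)^3$ given by three linear forms defining a point $p$. See
\cite{Ba}, \cite[\S9]{Ha80}, and \cite{Ch}.
\end{facts}

\begin{lemma}\label{leBog}
Let $F$ be as in \eqref{se2}. Then $m(F)\ge-s(F)^2/4$. If $F$ is not
semistable, then it has a saturated subsheaf $\OO(a)$ with $a-c_1/2=s(F)/2$.
\end{lemma}

\begin{proof}
By \eqref{facts}(1), we may assume $F$ is not semistable. Then it has a
saturated subsheaf $\OO(a)$ with $a>c_1/2$. Apply \eqref{facts}(2) to $F(-a)$.
A general line misses $Y$, so on it, $F$ is an extension of $\OO(c_1-a)$ by
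$\OO(a)$. This extension splits; so $s(F)=2a-c_1$. Thus
$m(F)+s(F)^2/4=c_2(F(-a))=\deg Y\ge0$.
\end{proof}

\begin{definition}\label{deTau}
Given a coherent sheaf $F$ on $\PP$, let $\tau(F)$ be the least transcendence
degree of an algebraically closed field $K$, with $K_0\subset K\subset\Omega$,
such that $F$ is isomorphic to the pullback of a sheaf on $\PP^3_K$. This
variant of essential dimension lets us count the parameters of sheaves that
are not stable.

Let $Z$ be a component of a moduli space of stable sheaves. Embed the function
field of $Z$ in $\Omega$. The resulting $\Omega$-point represents a stable
sheaf $F$; call it a \emph{generic member} of $Z$. Every field $K$ as above
contains the function field. Thus $\dim Z\le\tau(F)$.
\end{definition}

\begin{lemma}\label{leTau}
\textup{(1)} Let $K\subset\Omega$ be an algebraically closed field, $Y$ a
$K$-scheme of finite type, and $O$ a nonempty locally closed subset of
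$Y_\Omega$. Then $O$ has a point defined over a field of transcendence degree
at most $\dim Y-\dim O$ over $K$.

\textup{(2)} Every coherent sheaf $F$ on $\PP$ satisfies
$\tau(F)\le\ext^1(F,F)$.
\end{lemma}

\begin{proof}
\textbf{For (1),} we may assume $Y$ is affine. The hyperplanes defined over
$K$ are Zariski dense among all hyperplanes. So we can cut by $\dim O$ of them
in such a way that the section of $O$ is nonempty and the section of $Y$ has
dimension at most $\dim Y-\dim O$. Any point of the section of $O$ will do.

\textbf{For (2),} take $l\gg0$, set $V:=H^0(F(l))$, and present $F$ as a
quotient of $V\otimes\OO(-l)$. The corresponding point of the Quot scheme has
a $\mathrm{GL}(V)$-orbit $O$ of dimension $(\dim V)^2-\dim\End F$. The tangent
space there has dimension $\dim O+\ext^1(F,F)$. The Quot scheme and its
components are defined over $K_0$. So apply (1) to a component containing $O$.
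\end{proof}

\section{Elementary Transforms}

\begin{setup}\label{se3}
Keep the setup of \eqref{se2}. Let $F$ be reflexive of rank $2$ on $\PP$. Let
$\Sigma\subset\PP$ be an integral surface, with equation $g$ of degree
$\delta$ and with function field $\kappa$. By a \emph{direction} of $F$ along
$\Sigma$, we mean a one-dimensional subspace $\lambda$ of $F\otimes\kappa$.
Set
\[
 F^\lambda:=\ker\bigl(F\to(F\otimes\kappa)/\lambda\bigr).
\]
Then $F/F^\lambda$ is torsion free of rank $1$ on $\Sigma$. So $F^\lambda$ is
reflexive, and $c_1(F^\lambda)=c_1(F)-\delta$.

The image of $gF\subset F^\lambda$ in $F^\lambda\otimes\kappa$ is a direction
$\lambda^*$ of $F^\lambda$; call it the \emph{opposite} of $\lambda$. Then
\begin{equation}\label{eqInv}
 (F^\lambda)^{\lambda^*}=gF\cong F(-\delta),
\end{equation}
since both sides are reflexive and they agree in codimension $1$.

Let $H$ be a general plane, and $\nu\colon\widetilde C\to C$ the normalization
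of the integral curve $C:=\Sigma\cap H$. Then $\lambda$ specializes to a line
subbundle of $\nu^*F$. Denote its degree by $\deg\lambda$, and set
\[
 y(\lambda):=\deg\lambda-\delta\,c_1(F)/2 .
\]
Two distinct directions along $\Sigma$ satisfy
$y(\lambda_1)+y(\lambda_2)\le0$. If $\Sigma$ is a plane, then $\lambda$
defines a saturated subsheaf $\OO_\Sigma(\deg\lambda)$ of the bundle
$(F_\Sigma)^{\vee\vee}$.
\end{setup}

\begin{lemma}\label{lePlane}
Let $V$ be a rank $2$ bundle on a plane, $C$ an integral curve of degree
$\delta$ in it, and $\nu\colon\widetilde C\to C$ the normalization. Let $A$ be
a line subbundle of $\nu^*V$, with quotient $B$. Set
$y:=\deg A-\delta c_1(V)/2$ and $V':=\ker(V\to\nu_*B)$. Then
\begin{gather}
 s(V')\le s(V)+\delta,\label{eqP1}\\
 m(V')=m(V)-y-\delta^2/4+\eta\quad\text{with}\quad
   0\le\eta\le(\delta-1)(\delta-2)/2,\label{eqP2}\\
 y\le m(V)+\delta^2/4+(s(V)+\delta)^2/4.\label{eqP3}
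\end{gather}
\end{lemma}

\begin{proof}
Note $V'$ is a bundle with $c_1(V')=c_1-\delta$, where $c_1:=c_1(V)$. On a
general line, $V'$ embeds in $V$. So its larger degree is at most that of $V$,
and its smaller degree is at least that of $V$ minus $\delta$. Thus
\eqref{eqP1} holds.

Set $Q:=V/V'\subset\nu_*B$. Then $Q$ generates $\nu_*B$ over
$\nu_*\OO_{\widetilde C}$. As $\Omega$ is infinite, locally one element of $Q$
does so. Hence the colength of $Q$ is at most that of $\OO_C$ in
$\nu_*\OO_{\widetilde C}$. So $\chi(Q)-\chi(\OO_C)=\deg B+\eta$ with
$0\le\eta\le p_a(C)$. Therefore, $\mathrm{ch}_2(Q)=\deg B+\eta-\delta^2/2$.
But $\deg B=\delta c_1/2-y$, and $m=c_1^2/4-\mathrm{ch}_2$. Thus \eqref{eqP2}
holds.

Finally, \eqref{leBog} and \eqref{eqP1} give $m(V')\ge-(s(V)+\delta)^2/4$. As
$\eta\le\delta^2/2$, now \eqref{eqP2} yields \eqref{eqP3}.
\end{proof}

\begin{proposition}\label{prTr}
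In the setup of \eqref{se3}, set $y:=y(\lambda)$ and $m:=m(F)$.

\textup{(1)} Then $s(F^\lambda)\le s(F)+\delta$ and
$y\le m+\delta^2/4+(s(F)+\delta)^2/4$.

\textup{(2)} Then $|m(F^\lambda)-(m-y)|\le\delta^2/4$ and
$|y(\lambda^*)+y|\le\delta^2/2$.

\textup{(3)} If $\Sigma$ is a plane, then $m(F^\lambda)=m-y-1/4$ and
$y(\lambda^*)=-y-1/2$; that is, $\deg\lambda^*=c_1(F)-1-\deg\lambda$.
\end{proposition}

\begin{proof}
Let $H$ be a general plane. Apply \eqref{lePlane} to $V:=F_H$ and the
subbundle defined by $\lambda$. Then $V'=(F^\lambda)_H$, since both are
locally free subsheaves of $V$, and they agree off $C$ and at its generic
point. Restriction to $H$ preserves $m$ and $s$. Thus (1) holds, and so do the
first assertions of (2) and (3). Apply the latter also to $F^\lambda$ and
$\lambda^*$, and use \eqref{eqInv}; the remaining assertions follow.
\end{proof}

\begin{lemma}\label{leCount}
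In the setup of \eqref{se3}, assume $F^\lambda$ and $\Sigma$ are defined over
an algebraically closed subfield $K$ of\/ $\Omega$. Let $\pi\colon X\to\Sigma$
be a resolution defined over $K$. Let $A$ be the saturated invertible subsheaf
of $(\pi^*F^\lambda)^{\vee\vee}$ defined by $\lambda^*$, and set
$W:=(\pi^*F^\lambda)^{\vee\vee}\otimes A^{-1}$.

\textup{(1)} Then $F$ is defined over an extension of $K$ of transcendence
degree at most $(\delta-1)(\delta-2)/2+h^0(W)-1$ over $K$.

\textup{(2)} Then $h^0(W)\le\sum_{j\ge0}h^0\bigl(W(-j)|_{\widetilde C}\bigr)$.
In particular, if $X=\Sigma$ is a plane and $W$ restricts to
$\OO(d_1)\oplus\OO(d_2)$ on a general line, then $h^0(W)\le b(d_1)+b(d_2)$.
\end{lemma}

\begin{proof}
By Bertini's Theorem, the preimage in $X$ of a general plane is smooth and
irreducible; so it is $\widetilde C$.

\textbf{For (1),} note $H^1(\OO_X(-\widetilde C))=0$, as $\widetilde C$ is nef
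and big. So each component of the Picard scheme of $X$ has dimension at most
the genus of $\widetilde C$, so at most $(\delta-1)(\delta-2)/2$. Hence $A$ is
defined over an algebraically closed extension of $K$ of at most that
transcendence degree. The embedding of $A$ is given, up to a scalar, by a
point of the projective space of $H^0(W)$. So a further extension of
transcendence degree at most $h^0(W)-1$ suffices to define $\lambda^*$. By
\eqref{eqInv}, it suffices to define $F$. Thus (1) holds.

\textbf{For (2),} filter $H^0(W)$ by order of vanishing along $\widetilde C$.
\end{proof}

\begin{proposition}\label{prRec}
In the setup of \eqref{se3}, set $y:=y(\lambda)$ and $m:=m(F)$ and
$\mu:=\mu(F)$. Assume $y\ge0$. Let $z+\delta c_1(F^\lambda)/2$ be the largest
degree of a line subbundle of $\nu^*F^\lambda$. Then
\begin{gather}
 -O(1)\le z\le\min\{y,\,m-y\}+O(1),\label{eqz}\\
 \tau(F)\le\tau(F^\lambda)+(y^2+z^2)/\delta+O(\mu),\label{eqRec}
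\end{gather}
where the constants depend only on upper bounds for $s(F)$ and $\delta$. If\/
$\Sigma$ is a plane, then $2z$ is the spread of
$(F^\lambda|_\Sigma)^{\vee\vee}$.
\end{proposition}

\begin{proof}
The last assertion holds as $\widetilde C$ is then a general line in $\Sigma$.

By the Riemann--Roch Theorem, $-z$ is at most the genus of $\widetilde C$.
Next, apply \eqref{eqP3} to $(F^\lambda)_H$. Owing to \eqref{prTr}, it gives
$z\le m(F^\lambda)+O(1)=m-y+O(1)$. Further, a line subbundle of
$\nu^*F^\lambda$ either is the one defined by $\lambda^*$ or maps injectively
to the quotient by it. So $z\le|y(\lambda^*)|\le y+O(1)$. Thus \eqref{eqz}
holds.

Adjoin the coefficients of $g$ to a field of definition of $F^\lambda$ of
transcendence degree $\tau(F^\lambda)$. Then \eqref{leCount}(1) gives
$\tau(F)\le\tau(F^\lambda)+h^0(W)+O(1)$. Now, $W|_{\widetilde C}$ is an
extension of line bundles of degrees
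\[
 d_1:=-y(\lambda^*)+z=y+z+O(1)\quad\text{and}\quad
 d_2:=-y(\lambda^*)-z=y-z+O(1).
\]
Both are $O(\mu)$. A line bundle of degree $d$ has at most $\max\{d+1,0\}$
independent sections, and twisting by $\OO(-j)$ lowers the degree by
$j\delta$. So \eqref{leCount}(2) gives
\[
 h^0(W)\le(d_1^2+d_2^2)/(2\delta)+O(\mu)=(y^2+z^2)/\delta+O(\mu).
\]
Thus \eqref{eqRec} holds.
\end{proof}

\section{Unstable Surfaces}

\begin{setup}\label{se4}
Keep the setup of \eqref{se2}. Fix $s\ge0$. Let $F$ be reflexive of rank $2$
on $\PP$ with $s(F)\le s$. Set $m:=m(F)$ and $\mu:=\mu(F)$. Unless stated
otherwise, implied constants depend only on $s$. So $m=\mu+O(1)$ by
\eqref{leBog}. Form the graded $S$-module
\[
 \textstyle M:=\bigoplus_j M_j\quad\text{with}\quad M_j:=\Ext^1(F,F(j)).
\]

Note $M_j=0$ for $j\ll0$. Indeed, $F$ has depth at least $2$ at every closed
point. So it has a locally free resolution $0\to L_1\to L_0\to F\to0$.
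Moreover, $H^0(L_1^\vee\otimes F(j))$ and $H^1(L_0^\vee\otimes F(j))$ vanish
for $j\ll0$.
\end{setup}

\begin{lemma}\label{leHalf}
There is a constant $c\ge0$, depending only on $s$, with this property: if
$T\ge0$ and $M_j=0$ for $j<-T$, then
\[
 \dim M_j\le(T+j+3)(2\mu+c)\quad\text{for}\quad -T\le j\le0 .
\]
\end{lemma}

\begin{proof}
Let $h$ and $\ell$ be general linear forms. Let $H$ be the plane $h=0$, and
$L$ the line $h=\ell=0$. Then $F$ is locally free along $H$. Set
$U:=\mathcal End(F_H)$. Multiplication by $h$ yields the exact sequence
\begin{equation}\label{eqLES}
 M_{j-1}\xrightarrow{h}M_j\to H^1(U(j))\to\Ext^2(F,F(j-1))
 \xrightarrow{h}\Ext^2(F,F(j)).
\end{equation}
Set $N_j:=M_j/hM_{j-1}\subset H^1(U(j))$ and $n_j:=\dim N_j$. Then
$\dim M_j\le\sum_{i=-T}^jn_i$.

Note $U_L=\OO(s(F))\oplus\OO^2\oplus\OO(-s(F))$. So
$\sum_{j\le0}h^0(U_L(j))=O(1)$. Hence $h^0(U(j))=O(1)$ for $j\le0$. By
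duality, $h^2(U(j))=O(1)$ for $j\ge-3$. But $\chi(U(j))=4b(j)-4m$. Thus
\begin{equation}\label{eqh1}
 n_j\le h^1(U(j))=4\mu+O(1)\quad\text{for}\quad j=-1,\,0.
\end{equation}

Multiplication by $\ell$ carries $N_{j-1}$ into $N_j$. On $H^1(U(j-1))$, its
kernel is a quotient of $H^0(U_L(j))$. So $n_{j-1}\le n_j+h^0(U_L(j))$. Thus
\begin{equation}\label{eqMono}
 n_i\le n_j+O(1)\quad\text{for all}\quad i\le j\le0.
\end{equation}

Take $j:=-1$ in \eqref{eqLES}. By Serre duality, the last map is dual to
$h\colon M_{-3}\to M_{-2}$. So its kernel is dual to $N_{-2}$. Hence
\[
 n_{-1}+n_{-2}=h^1(U(-1))=4\mu+O(1).
\]
So \eqref{eqMono} yields $n_{-2}\le2\mu+O(1)$, and then $n_i\le2\mu+O(1)$ for
all $i\le-2$. Sum these bounds and those in \eqref{eqh1}.
\end{proof}

\begin{theorem}\label{thSurf}
\textup{(1)} Always, $\ext^1(F,F)\le4\mu^2+O(\mu^{3/2})$.

\textup{(2)} Fix $\gamma>0$, and let constants depend on $\gamma$ too. Assume
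$\ext^1(F,F)\ge\gamma\mu^2$ and $\mu$ is large. Then $F$ has a direction
$\lambda$ along an integral surface of degree $\delta=O(1)$ such that
$y(\lambda)>0$ and
\[
 \ext^1(F,F)\le4\mu\,y(\lambda)/\delta+O(\mu^{3/2}).
\]
\end{theorem}

\begin{proof}
We may assume $M_0\neq0$. Let $T$ be the largest integer with $M_{-T}\ne0$.
Let $d$ be the least positive integer with $(d+1)(d+2)>6(2\mu+c)$. Then
$d=O(\mu^{1/2})$. By \eqref{leHalf},
\begin{equation}\label{eqT}
 \ext^1(F,F)\le(T+3)(2\mu+c).
\end{equation}
If $T\le d$, then $\ext^1(F,F)=O(\mu^{3/2})$; so (1) holds, and the hypothesis
of (2) fails. Therefore, assume $T>d$.

Fix a nonzero $\xi\in M_{-T}$. By \eqref{leHalf},
\[
 \dim M_{d-T}\le(d+3)(2\mu+c)<(d+1)(d+2)(d+3)/6=\dim S_d.
\]
So $f\xi=0$ for some nonzero $f\in S_d$. Hence $\xi$ is the coboundary of a
nonzero map $F\to(F/fF)(d-T)$. Factor $f$ into irreducible forms $g_i$. Then
$F/fF$ has a filtration with quotients $(F/g_iF)(-e_i)$, where $e_i\ge0$. So
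there is an integral surface $\Sigma$, of degree $\delta\le d$, with a nonzero
map
\[
 \varphi\colon F_\Sigma\to F_\Sigma(-t)\quad\text{where}\quad t\ge T-d>0.
\]

As $F$ is reflexive, $F_\Sigma$ is torsion free on $\Sigma$. So $\varphi$ is
nonzero at the generic point. On the curve $\widetilde C$ of \eqref{se3}, its
determinant is a section of $\OO(-2t)$, so vanishes. Thus $\varphi$ has
generic rank $1$. Its kernel and image define directions $\lambda_1$ and
$\lambda_2$. On $\widetilde C$, the quotient of $\nu^*F$ by $\lambda_1$ embeds
in $\lambda_2(-t)$. So $\delta c_1(F)-\deg\lambda_1\le\deg\lambda_2-t\delta$;
that is, $y(\lambda_1)+y(\lambda_2)\ge t\delta$.

Hence one of the two directions, say $\lambda$, has
$y:=y(\lambda)\ge\delta(T-d)/2>0$. So \eqref{eqT} gives
\begin{equation}\label{eqy}
 \ext^1(F,F)\le(2y/\delta+d+3)(2\mu+c).
\end{equation}
But $y\le\mu+O(\delta^2)$ by \eqref{prTr}(1). As $\delta\le d$, it follows
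that $y=O(\mu)$ and $y/\delta\le\mu+O(\mu^{1/2})$. Thus \eqref{eqy} yields (1)
and the inequality in (2).

Finally, under the hypothesis of (2), that inequality gives
$y/\delta\ge\gamma\mu/5$. But $y=O(\mu)$. Thus $\delta=O(1)$, and (2) holds.
\end{proof}

\section{Asymptotic Bounds}

\begin{setup}\label{se5}
Consider a sequence of reflexive sheaves $F$ of rank $2$ on $\PP$; we omit the
index, and set $m:=m(F)$. Say the sequence has \emph{growth} $\gamma$ if the
spreads are bounded, if $m\to\infty$, and if $\tau(F)/m^2\to\gamma$. Let
$\Gamma$ be the supremum of the growths of all such sequences. Then
$\Gamma\le4$ by \eqref{leTau}(2) and \eqref{thSurf}(1).
\end{setup}

\begin{lemma}\label{leLim}
Given a sequence of growth $\gamma>0$, we can pass to a subsequence, and find
directions $\lambda$ along integral surfaces of a fixed degree $\delta$, such
that the numbers $y$ and $z$ of \eqref{prRec} satisfy $y/m\to\alpha$ and
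$z/m\to\beta$, where
\begin{gather*}
 \delta\gamma/4\le\alpha\le1\quad\text{and}\quad
 0\le\beta\le\min\{\alpha,\,1-\alpha\},\\
 \gamma\le\Gamma(1-\alpha)^2+(\alpha^2+\beta^2)/\delta.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{leTau}(2), we may apply \eqref{thSurf}(2) with $\gamma/2$ for
$\gamma$. Pass to a subsequence on which $\delta$ is constant and the limits
exist. Then $\gamma\le4\alpha/\delta$. Also, $\alpha\le1$ by \eqref{prTr}(1),
and \eqref{eqz} gives the bounds on $\beta$.

By \eqref{prTr}, the $F^\lambda$ have bounded spread, and
$m(F^\lambda)/m\to1-\alpha$. Hence
$\limsup\tau(F^\lambda)/m^2\le\Gamma(1-\alpha)^2$. Indeed, if $\alpha<1$, use
the definition of $\Gamma$; if $\alpha=1$, use \eqref{thSurf}(1). Thus
\eqref{eqRec} yields the last inequality.
\end{proof}

\begin{theorem}\label{thOne}
We have $\Gamma\le1$.
\end{theorem}

\begin{proof}
Suppose $\Gamma>1$. Take any sequence of growth $\gamma>1$, and apply
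\eqref{leLim}. Then $1/4\le\alpha\le1$, and
\[
 \gamma\le\Gamma(1-\alpha)^2+\alpha^2+\min\{\alpha,\,1-\alpha\}^2 .
\]
The right side is convex in $\alpha$ on $[1/4,\,1/2]$ and on $[1/2,\,1]$. So
\[
 \gamma\le\max\{\,(9\Gamma+2)/16,\ (\Gamma+2)/4,\ 1\,\}.
\]
This bound is independent of the sequence, and it is less than $\Gamma$. Thus
the definition of $\Gamma$ is contradicted.
\end{proof}

\begin{lemma}\label{leOrder}
Let $E$ be a stable rank $2$ bundle on $\PP$ with $c_1\in\{0,-1\}$ and
$c_2=n$. Then every direction of $E$ along a plane has degree at most
$\lceil n/2\rceil-1$.
\end{lemma}

\begin{proof}
Say the plane is $\Pi$, and the degree is $r\ge0$. Then
$H^0(E_\Pi(-r))\neq0$, but $H^0(E(-r))=0$. So $H^1(E(-r-1))\ne0$. By
\eqref{facts}(3), some $k_i$ is at least $r$. So the spectrum contains all the
integers from $c_1-r$ to $r$. Thus $n\ge2r+1$.
\end{proof}

\begin{corollary}\label{coPlane}
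In \eqref{leLim}, the following hold.

\textup{(1)} If the sheaves are stable bundles and $\gamma\ge3/4$, then
$\delta=1$ and $\alpha=\beta=1/2$.

\textup{(2)} If $\gamma\ge1$, then $\delta=1$ and $\alpha=1$.
\end{corollary}

\begin{proof}
Set $\Phi(\alpha):=(1-\alpha)^2+(\alpha^2+\min\{\alpha,1-\alpha\}^2)/\delta$.
Then $\gamma\le\Phi(\alpha)$ by \eqref{leLim} and \eqref{thOne}, with equality
only if $\beta=\min\{\alpha,1-\alpha\}$. Also, $\Phi$ is strictly convex on
each side of $1/2$.

Assume $\gamma\ge3/4$. Suppose $\delta\ge2$. Then $\alpha\ge3/8$. But
$\Phi(3/8)\le17/32$, and both $\Phi(1/2)$ and $\Phi(1)$ are at most $1/2$; so
$\Phi(\alpha)<3/4$, a contradiction. Thus $\delta=1$ and $\alpha\ge3/16$.
Moreover,
\[
 \Phi(3/16)=187/256<3/4,\qquad\Phi(1/2)=3/4,\qquad\Phi(1)=1 .
\]
Thus (2) holds. In (1), note $\alpha\le1/2$ by \eqref{leOrder}. Thus (1)
holds.
\end{proof}

\section{The Largest Family of Bundles}

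\begin{setup}\label{se6}
Fix $c_1\in\{0,-1\}$ and $n$, with $n$ even if $c_1=-1$. Set
$k:=\lceil n/2\rceil$, and assume $k\ge3$. Define a bundle $G$ and a number
$D$ by the following table, in which $N$ stands for any null-correlation
bundle:
\[
\begin{array}{c|c|c|c|c}
 \text{Case}&c_1&n&G&D\\ \hline
 \mathrm{I}&0&2k-1&\OO^2&3k^2+4k+1\\
 \mathrm{II}&0&2k&N&3k^2+4k+8\\
 \mathrm{III}&-1&2k&\OO\oplus\OO(-1)&3k^2+7k+2
\end{array}
\]
In each case, $c_1(G)=c_1$ and $c_2(G)=n-2k+1+c_1$. Also, $D$ is the number
displayed in the introduction, and
\begin{equation}\label{eqD}
 D=b(2k-1-c_1)+2b(k-c_1/2)+O(1).
\end{equation}
\end{setup}

\begin{lemma}\label{leLocal}
Let $V$ be a rank $2$ bundle on $\PP$, and $\lambda$ a direction along a plane
$\Pi$. Work near a point of\/ $\Pi$. Let $w$ be a section of $V$ whose
restriction generates the saturated subsheaf of $V_\Pi$ defined by $\lambda$,
and let $Z$ be the finite zero scheme of this restriction.

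\textup{(1)} Then $V^\lambda|_\Pi=\OO_\Pi w\oplus I_Z\,\iota$, where $\iota$
spans $\lambda^*$.

\textup{(2)} Let $\psi$ be a regular function, and $\lambda'$ the direction of
$V^\lambda$ spanned by $w+\psi\iota$. Then $(V^\lambda)^{\lambda'}$ is locally
free off $Z\cap\{\psi=0\}$.
\end{lemma}

\begin{proof}
Let $u$ be a local equation of $\Pi$, and $e_1,e_2$ a basis of $V$. Say
$w=\sigma_1e_1+\sigma_2e_2$.

\textbf{For (1),} note that $V^\lambda$ is generated by $w$, $ue_1$, $ue_2$.
The relations are generated by $u\cdot w=\sigma_1(ue_1)+\sigma_2(ue_2)$, since
$u,\sigma_1,\sigma_2$ have only finitely many common zeros. So (1) holds, with
$ue_1$ and $ue_2$ restricting to $\sigma_2\iota$ and $-\sigma_1\iota$.

\textbf{For (2),} note that, off $Z$, the sheaf $V^\lambda$ is locally free,
and $\lambda'$ is a subbundle of its restriction. So there,
$(V^\lambda)^{\lambda'}$ is locally free. Next, assume $\psi$ is a unit, and
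lift it to $\PP$. The two sections
\[
 \sigma_2w+\psi ue_1\quad\text{and}\quad\sigma_1w-\psi ue_2
\]
restrict to multiples of $w+\psi\iota$; so they lie in
$(V^\lambda)^{\lambda'}$. Their determinant with respect to $e_1,e_2$ is
$-\psi^2u^2$. Hence they generate a free subsheaf, which agrees with the
reflexive sheaf $(V^\lambda)^{\lambda'}$ in codimension $1$, so everywhere.
Thus (2) holds.
\end{proof}

\begin{construction}\label{sbCon}
The following construction reverses two reduction steps; for Cases I and III,
compare \cite[\S9]{Ha80}.

Take $G$ as in \eqref{se6}, a plane $\Pi$, and a section $\sigma$ of
$G_\Pi(k-c_1)$ whose zero scheme $Z$ is finite. Such a $\sigma$ exists, as the
bundle is globally generated. It defines a direction of degree $c_1-k$; let
$F_1\subset G$ be the transform. As $H^1(G(k-c_1-1))=0$, we can lift $\sigma$
to $\PP$. So \eqref{leLocal}(1) gives
\[
 F_1|_\Pi\cong\OO_\Pi(c_1-k)\oplus I_Z(k-1).
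\]
Hence the directions $\lambda'$ of $F_1$ of degree $c_1-k$ along $\Pi$ are
those spanned by the pairs $(1,\psi)$ with $\psi\in H^0(\OO_\Pi(2k-1-c_1))$.
Take one, and set
\[
 E:=F_1^{\lambda'}(1).
\]
Then $G(-1)\subset F_1\subset E\subset G(1)$, and these inclusions are
isomorphisms off $\Pi$.

Let $\cP$ be the set of all $(G,\Pi,\sigma,\lambda')$, with $\sigma$ taken up
to a scalar; here $G$ varies only in Case II. The triples $(G,\Pi,\sigma)$
form an open subset of a projective bundle. Locally on it, the lift of
$\sigma$ can be chosen algebraically; so $\cP$ is an affine-space bundle over
it. Thus $\cP$ is an irreducible variety defined over $K_0$.

The group $\Aut(G)/\mathbb G_m$ acts on $\cP$. In the three cases, its
dimension $a$ is $3$, $0$, and $5$, and $h^0(G_\Pi(k-c_1))$ is $2b(k)$,
$2b(k)-1$, and $b(k+1)+b(k)$. So $\dim\cP-a$ is equal, respectively, to
\begin{gather*}
 3+(2b(k)-1)+b(2k-1)-3,\\
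 5+3+(2b(k)-2)+b(2k-1),\\
 3+(b(k+1)+b(k)-1)+b(2k)-5 .
\end{gather*}
Thus, in each case, $\dim\cP-a=D$.
\end{construction}

\begin{proposition}\label{prFam}
The construction defines a map $\cP^\circ\to M(c_1,n)$ on a dense open subset
$\cP^\circ$ of $\cP$ defined over $K_0$. The closure $Z_0$ of its image is
irreducible of dimension $D$. Moreover, every orbit in $\cP$ has dimension
$a$.
\end{proposition}

\begin{proof}
Apply \eqref{prTr}(3) twice. It gives $c_1(E)=c_1$ and
$m(E)=m(G)+2k-1-c_1$; so $c_2(E)=n$. The sheaves $F_1/G(-1)$ and $E/F_1$ are
torsion free of rank $1$ on $\Pi$, of degrees $c_1-k$ and $c_1-k+1$. Both
degrees are negative, and $H^0(G(-1))=0$. So $H^0(E)=0$. Thus $E$ is stable.

If $\psi$ vanishes nowhere on $Z$, then $E$ is locally free by
\eqref{leLocal}(2). So by generic flatness, the map exists on some
$\cP^\circ$.

Let's recover the data from $E$. Along $\Pi$, the opposite of $\lambda'$ is a
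direction of $E$ of degree $k-1\ge2$. On any other plane $\Pi'$, we have
$E_{\Pi'}\subset G_{\Pi'}(1)$ and $H^0(G_{\Pi'}(-1))=0$; so every direction
along $\Pi'$ has degree at most $1$. Thus $E$ determines $\Pi$. Further, $F_1$
is the transform of $E$ along its only direction on $\Pi$ with $y>0$, and
$G(-1)$ arises from $F_1$ in the same way. Hence two points of $\cP$ give
isomorphic sheaves iff they lie in the same orbit.

Finally, an automorphism of $G$ that fixes a point of $\cP$ induces an
automorphism of the stable sheaf $E$; so it is a scalar. Thus every orbit has
dimension $a$, and $\dim Z_0=\dim\cP-a=D$.
\end{proof}

\begin{lemma}\label{leEnd}
Let $E$ be a stable bundle with Chern classes $c_1$ and $n$. Let $\lambda_0$
be a direction of $E$ along a plane $\Pi$, and $\lambda_1$ one of
$F_1:=E^{\lambda_0}$ along $\Pi$. Assume both have degree $k-1$, and
$\tau(E)\ge D$. Then $E$ arises from an $\Omega$-point of $\cP^\circ$.
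\end{lemma}

\begin{proof}
Set $G':=F_1^{\lambda_1}(1)$. By \eqref{prTr}(3), it has the same $c_1$ and
$c_2$ as $G$. Moreover, $\lambda_0^*$ is a direction of $F_1$ of degree
$c_1-k$, and $\lambda_1^*$ gives a direction of $G'$ of degree $c_1-k$. Also,
$H^0(G'(-1))=0$, as $G'(-1)\subset E$.

In Cases I and III, note $c_2(G')=0$. So $G'$ is not stable by
\eqref{facts}(4). Hence it has a nonzero section, which vanishes on no
divisor. So \eqref{facts}(2) gives $G'\cong G$. In Case II, if $G'$ is stable,
then it is a null-correlation bundle.

In all these situations, \eqref{eqInv} shows that $E$ arises from a point of
$\cP$. If the orbit of this point missed $\cP^\circ$, then \eqref{leTau}(1)
would give $\tau(E)\le\dim(\cP-\cP^\circ)-a<D$. Thus the assertion holds.

It remains to exclude the possibility that Case II holds and $G'$ is not
stable. Then \eqref{facts}(2) gives a line $L$ and an exact sequence
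\begin{equation}\label{eqLine}
 0\to\OO\to G'\to I_L\to0 .
\end{equation}
Its class is a nonzero section of $\OO_L(2)$, whose zeros are the points where
$G'$ is not locally free. Let's see there is just one such point.

The directions $\lambda_1$ and $\lambda_0^*$ are distinct, and their degrees
add up to $c_1(F_1)$. So they split $\cF_1:=(F_1|_\Pi)^{\vee\vee}$ as
$\OO(k-1)\oplus\OO(-k)$. Apply \eqref{leLocal} to $E$ and $\lambda_0$. Owing
to the splitting, $\lambda_1$ is locally spanned by an element $w+\psi\iota$.
Let $Z'$ be the subscheme of $Z$ defined locally by $\psi$. Then
\[
 E/F_1=I_Z(1-k)\quad\text{and}\quad F_1/G'(-1)=I_{Z'}(-k),
\]
and $G'$ is locally free off $Z'$. Now, $Z$ has length
$c_2(E(1-k))=k^2+1$. Also, $\chi(E)=2-4k$, and $b(1-k)+b(-k)=(k-2)^2$. Hence
\[
 \chi(G'(-1))=2-4k-(k-2)^2+(k^2+1)+\operatorname{length}Z'
  =\operatorname{length}Z'-1 .
\]
But $\chi(G'(-1))=0$ by \eqref{eqLine}. Thus $Z'$ is a single point $p$.
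Therefore, the section of $\OO_L(2)$ has a double zero at $p\in\Pi$, and $G'$
is determined by $L$ and $p$.

Set $\mathcal G:=(G'_\Pi)^{\vee\vee}$, and use \eqref{leCount}(2). If
$L\not\subset\Pi$, then $(\Pi,p,L)$ depends on $7$ parameters. A general line
in $\Pi$ misses $L$, so $\mathcal G$ is trivial on it. Thus
$h^0(\mathcal G(k))\le2b(k)$. If $L\subset\Pi$, then $(\Pi,p,L)$ depends on
$6$ parameters. On a general line in $\Pi$, the section in \eqref{eqLine} has
one simple zero, so $\mathcal G$ restricts to $\OO(1)\oplus\OO(-1)$. Thus
$h^0(\mathcal G(k))\le2b(k)+1$.

The direction $\lambda_1^*$ is a point of the projective space of
$H^0(\mathcal G(k))$. Let $\theta$ be the composition
$G'\to I_L\to\OO\to G'$. At the generic point of $\Pi$, it is nonzero and
nilpotent. Its kernel there is a direction of nonnegative degree, so is not
$\lambda_1^*$. Hence the automorphisms $1+t\theta$ move $\lambda_1^*$ along a
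curve. By \eqref{leTau}(1), in either case, $F_1$ and $\Pi$ are therefore
defined over a field of transcendence degree at most $2b(k)+5$.

Finally, $h^0(\cF_1(k))-1=b(2k-1)$. So \eqref{leCount}(1) gives
\[
 \tau(E)\le2b(k)+5+b(2k-1)=D-1,
\]
contrary to hypothesis.
\end{proof}

\begin{theorem}\label{thMain}
For all large $n$, the space $M(c_1,n)$ has dimension $D$, and $Z_0$ is its
only irreducible component of that dimension.
\end{theorem}

\begin{proof}
Suppose not. By \eqref{prFam}, for infinitely many $n$, there is then a
component other than $Z_0$ of dimension at least $D$. Let $E$ be a generic
member; so $\tau(E)\ge D$. We may assume the same case of \eqref{se6} holds
throughout. The spreads are at most $1$ by \eqref{facts}(1). So a subsequence
has growth $\gamma\ge3/4$.

Pass to the subsequence given by \eqref{leLim}, and apply
\eqref{coPlane}(1). Thus each $E$ has a direction $\lambda_0$ along a plane
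$\Pi$, with $\deg\lambda_0=k+o(k)$. Moreover, set $F_1:=E^{\lambda_0}$; then
$\cF_1:=(F_1|_\Pi)^{\vee\vee}$ has spread $2k+o(k)$. So $\cF_1$ is not
semistable, by \eqref{facts}(1). Hence \eqref{leBog} provides a direction
$\lambda_1$ of $F_1$ with $y(\lambda_1)=s(\cF_1)/2$. Define integers $f$ and
$e$ by
\[
 \deg\lambda_0=k-1-f\quad\text{and}\quad\deg\lambda_1=k-1-f-e.
\]
Then $e$ and $f$ are $o(k)$. Note $f\ge0$ by \eqref{leOrder}. Next,
$\deg\lambda_0^*=c_1-k+f$ by \eqref{prTr}(3); so $\lambda_0^*\ne\lambda_1$.
Hence $\deg\lambda_0^*+\deg\lambda_1\le c_1-1$; that is, $e\ge0$.

Set $F_2:=F_1^{\lambda_1}$ and $\varepsilon:=e+f+1$. By \eqref{prTr}, the
spread of $F_2$ is at most $3$, and $m(F_2)=m(G)+2f+e$. So
$\tau(F_2)=O(\varepsilon^2)$ by \eqref{leTau}(2) and \eqref{thSurf}(1). Let's
now recover $F_1$ from $F_2$, and $E$ from $F_1$, using \eqref{leCount}.

For $F_1$ and $\lambda_1$, the bundle $W$ of \eqref{leCount} has, on a general
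line, the two degrees $y(\lambda_1)+1/2\pm z$. Here
$y(\lambda_1)+1/2=k-c_1/2-f-e$. Also, $z=O(\varepsilon)$ by \eqref{eqz}, since
$m(F_1)-y(\lambda_1)=m(F_2)+1/4$. So \eqref{eqb} gives
\[
 h^0(W)\le2b(k-c_1/2-f-e)+O(\varepsilon^2).
\]

For $E$ and $\lambda_0$, the bundle $W$ is $\cF_1(k-c_1-f)$. On a general
line, its two degrees are $2k-1-c_1-2f-e$ and $e$. So
\[
 h^0(W)\le b(2k-1-c_1-2f-e)+O(\varepsilon^2).
\]

The plane $\Pi$ requires only $3$ parameters. So \eqref{leCount}(1) and
\eqref{eqD} yield
\[
 \tau(E)\le D-2k(2f+e)-2k(f+e)+O(\varepsilon^2).
\]
But $\tau(E)\ge D$. So $k(e+f)=O\bigl((e+f+1)^2\bigr)$. As $e+f=o(k)$, it
follows that $e=f=0$ when $n$ is large.

Therefore, \eqref{leEnd} applies; so $E$ represents a point of $Z_0$. But $E$
is a generic member of its component. Hence that component lies in $Z_0$, so
is equal to $Z_0$, a contradiction.
\end{proof}

\section{Reflexive Sheaves}

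\begin{setup}\label{se7}
Fix $c_1\in\{0,-1\}$. Let $R(c_1,n)$ be the disjoint union, over all $c_3$, of
the moduli spaces of stable reflexive sheaves of rank $2$ on $\PP^3$ with
Chern classes $c_1$, $n$, $c_3$. With $R_p$ as in \eqref{facts}(4), set
\begin{alignat*}{3}
 B&:=\OO(-1)^2&\quad\text{and}\quad D'&:=n^2+3n+1&\qquad&\text{if }c_1=-1,\\
 B&:=R_p&\quad\text{and}\quad D'&:=n^2+2n+5&&\text{if }c_1=0.
\end{alignat*}
Note $c_1(B)=c_1-1$, and $D'=2b\bigl(n-(c_1+1)/2\bigr)+O(1)$.
\end{setup}

\begin{theorem}\label{thRefl}
For all large $n$, the space $R(c_1,n)$ has dimension $D'$.
\end{theorem}

\begin{proof}
First, as in \cite[\S9]{Ha80}, take a direction $\lambda'$ of $B$ of degree
$c_1-n$ along a plane $\Pi$, and set $F:=B^{\lambda'}(1)$. By \eqref{prTr}(3),
its first two Chern classes are $c_1$ and $n$. Just as in the proof of
\eqref{prFam}, for large $n$, the sheaf $F$ is stable, it determines
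$(B,\Pi,\lambda')$ up to $\Aut(B)$, and the stabilizers consist of scalars.

The $\lambda'$ form a nonempty open subset of the projective space of
$H^0\bigl((B_\Pi)^{\vee\vee}(n-c_1)\bigr)$. If $c_1=-1$, then the number of
parameters is
\[
 3+(2b(n)-1)-3=D'.
\]
If $c_1=0$ and $p\notin\Pi$, then $B_\Pi$ is the twisted tangent bundle
$T_\Pi(-2)$, and the number is $6+(n^2+2n)-1=D'$. If $c_1=0$ and $p\in\Pi$,
then $B_\Pi=\OO(-1)\oplus I_p$, and the number is $5+(n+1)^2-1=D'$. Thus
$\dim R(c_1,n)\ge D'$. Moreover, by \eqref{leTau}(1), every $F$ of this form
has $\tau(F)\le D'$.

Now suppose that, for infinitely many $n$, there is a stable reflexive $F$
with Chern classes $c_1$ and $n$ and with $\tau(F)>D'$. A subsequence has
growth at least $1$. By \eqref{leLim} and \eqref{coPlane}(2), we may assume
each $F$ has a direction $\lambda$ along a plane with $y(\lambda)=n+o(n)$.

Note $c_1(F^\lambda)=c_1-1$ and $H^0(F^\lambda)=0$. So $F^\lambda$ is
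semistable if $c_1=-1$, and stable if $c_1=0$. By \eqref{facts}(1) and (4),
therefore, $m(F^\lambda)=m(B)+f$ for some integer $f\ge0$. By \eqref{prTr}(3),
\[
 y(\lambda)+1/2=n-(c_1+1)/2-f;
\]
so $f=o(n)$. Now, $\tau(F^\lambda)=O((f+1)^2)$ by \eqref{thSurf}(1), and
$z=O(f+1)$ by \eqref{eqz}. Hence \eqref{leCount} and \eqref{eqb} give
\[
 \tau(F)\le2b(y(\lambda)+1/2)+O\bigl((f+1)^2\bigr)
  =D'-2nf+O\bigl((f+1)^2\bigr).
\]
So $f=0$ when $n$ is large. Then $F^\lambda\cong B$ by \eqref{facts}(2) and
(4), for some $p$ if $c_1=0$. Also, $\deg\lambda^*=c_1-n$. By \eqref{eqInv},
thus $F$ is of the form above. So $\tau(F)\le D'$, a contradiction.
\end{proof}

\end{document}
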